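\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Critical points of fractional perimeters and\\ minimal hypersurfaces on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Critical points of the fractional $s$-perimeter on a compact manifold are shown to subconverge to a stationary integral varifold as $s\to1$, assuming nothing but an energy bound. The boundaries themselves converge, so the Bourgain--Brezis--Mironescu--D\'avila formula holds uniformly over such critical points. As an application, min-max nonlocal minimal hypersurfaces subconverge, in every dimension $n\ge3$, to minimal hypersurfaces which are smooth outside a set of dimension at most $n-8$.
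\end{abstract}

\section{Introduction and main results}

Some twenty-five years ago Bourgain, Brezis \& Mironescu \cite{bbm} and D\'avila \cite{davila} discovered that the Sobolev and BV seminorms are limits of normalized fractional seminorms. Kreuml \& Mordhorst \cite{km} extended this to a compact connected Riemannian manifold $M$ of dimension $n$, with geodesic distance $d$. For indicator functions their theorem concerns the fractional perimeter
\begin{equation}\label{Ps}
P_s(E):=\int_E\int_{E^c}K_s(x,y)\dd y\dd x,\qquad 0<s<1,
\end{equation}
with $K_s=d^{-n-s}$, which Caffarelli, Roquejoffre \& Savin \cite{crs} had studied in $\R^n$. It states that
\begin{equation}\label{bbm}
\lim_{s\to1^-}(1-s)P_s(E)=\omega P(E),
\end{equation}
where $P(E)$ is the perimeter of $E$ and $\omega$ is the volume of the unit ball of $\R^{n-1}$. A second natural choice in \eqref{Ps}, made by Caselli, Florit-Simon \& Serra \cite{cfsyau,cfssob}, is
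\[
K_s^h(x,y):=\frac{\pi^{n/2}}{2^s\,\Gamma(\frac{n+s}2)}\int_0^\infty H_t(x,y)\frac{\mathrm dt}{t^{1+s/2}},
\]
where $H_t$ is the heat kernel of $M$. On $\R^n$ the two kernels agree.

Formula \eqref{bbm} is about one fixed set. For geometry, the main question is whether the \emph{critical points} of $P_s$, called nonlocal minimal hypersurfaces, approximate those of $P$. For minimizers in $\R^n$ this was settled by Ambrosio, De Philippis \& Martinazzi \cite{adm} and Caffarelli \& Valdinoci \cite{cv}. On a compact manifold, however, the only minimizers are $\emptyset$ and $M$, whereas there are infinitely many critical points of min-max type \cite{cfsyau}. Building on estimates of Chan, Dipierro, Serra \& Valdinoci \cite{cdsv}, Florit-Simon \cite{florit} proved that in dimension $n=3$ critical points of class $C^2$ with bounded energy and bounded Morse index subconverge to smooth minimal surfaces. Recently Dipierro, Serra, Tsiamis \& Valdinoci \cite{dstv} extended the Euclidean sheet separation estimates of \cite{cdsv} to $n\le7$.

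The last three works rely on stability and on curvature estimates, which are available only in low dimensions. Convergence under an energy bound alone is posed as an open problem in \cite[Section 2]{florit}. The models are the compactness theorem of Allard \cite{allard} and the theorem of Hutchinson \& Tonegawa \cite{ht} on the Allen--Cahn equation. General critical points have been studied for fixed $s$ (\cite{msw}, \cite{www}, \cite{ww}), with constants depending on $s$.

The purpose of this paper is to solve that problem in all dimensions. The obstacle is that \eqref{bbm} fails for sets which vary with $s$. On the torus $\R^n/\mathbb Z^n$ and for $0<t<1$, the slab $E_s=\{0<x_n<t^{1/(1-s)}\}$ has perimeter $2$, while $(1-s)P_s(E_s)\to2t\omega$. So even flat sheets can carry a non-integer amount of energy.

To treat both kernels at once, we call a family $(K_s)_{3/4\le s<1}$ of non-negative symmetric functions on $M\times M$, locally Lipschitz off the diagonal, \emph{admissible} if there is a constant $A$ such that
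\begin{align}
|K_s-d^{-n-s}|&\le A\,d^{\frac12-n-s},\label{K1}\\
|D_X(K_s-d^{-n-s})|&\le A\,\|X\|_{C^1}\,d^{\frac12-n-s}\quad\text{a.e.}\label{K2}
\end{align}
for all smooth vector fields $X$ on $M$. Here $D_X$ is the derivative in the direction $(X(x),X(y))$. Both $d^{-n-s}$ and $K^h_s$ are admissible, see Lemma \ref{kernel}. A measurable set $E$ is a \emph{critical point} of $P_s$ if $P_s(E)<\infty$ and $\frac{\mathrm d}{\mathrm dt}\big|_{t=0}P_s(\psi_t(E))=0$ for the flow $\psi_t$ of every smooth vector field. We write $|\partial^*E|$ for the multiplicity one varifold of the reduced boundary of $E$.

\begin{theorem}\label{main}
Let $M$ be a compact connected Riemannian manifold without boundary of dimension $n\ge2$, and let $P_s$ be defined by admissible kernels. Let $s_j\to1^-$ and let $E_j$ be critical points of $P_{s_j}$ with
\[
\sup_j\,(1-s_j)P_{s_j}(E_j)<\infty.
\]
Then $E_j$ has finite perimeter for large $j$, and there is a stationary integral $(n-1)$-varifold $V$ on $M$ such that along a subsequence the following statements hold.
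\begin{enumerate}
\item $|\partial^*E_j|\to V$ as varifolds, and $\partial E_j\to\spt\|V\|$ in the Hausdorff distance.
\item $(1-s_j)P_{s_j}(E_j)\to\omega\|V\|(M)$.
\item The sets $E_j$ converge in $L^1$ to a set $E_\infty$ of finite perimeter. Up to an $\Hn$-null set, $\partial^*E_\infty$ is the set where the multiplicity of $V$ is odd.
\end{enumerate}
\end{theorem}

If $V=0$, the Hausdorff convergence means that $\partial E_j$ is eventually empty. No regularity, stability or index bound is assumed. In particular \eqref{bbm} is uniform on critical points:

\begin{corollary}\label{uniform}
For $M$ and $P_s$ as in Theorem \ref{main} and every $\Lambda>0$,
\[
\lim_{s\to1^-}\ \sup\big\{\,|(1-s)P_s(E)-\omega P(E)| : E\text{ is a critical point of }P_s,\ (1-s)P_s(E)\le\Lambda\big\}=0.
\]
\end{corollary}

Our second theorem is the nonlocal counterpart of the result of Tonegawa \& Wickramasekera \cite{tw} on stable phase interfaces and of its extension to bounded index by Guaraco \cite{guaraco}. As in \cite{cfsyau}, a critical point $E$ has \emph{index at most $m$} if any smooth vector fields $X_0,\dots,X_m$ have a combination $\sum a_iX_i$ with $\sum a_i^2=1$ whose flow satisfies $\frac{\mathrm d^2}{\mathrm dt^2}\big|_{t=0}P_s(\psi_t(E))\ge0$.

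\begin{theorem}\label{regular}
In Theorem \ref{main} let $n\ge3$ and $K_s=K_s^h$. Suppose that each $E_j$ has index at most $m$, and that $\partial E_j$ is a smooth hypersurface outside a closed set of Hausdorff dimension at most $n-3$. Then $\spt\|V\|$ is a smooth embedded minimal hypersurface outside a closed set which is empty if $n\le7$, finite if $n=8$, and of Hausdorff dimension at most $n-8$ if $n\ge9$. The regular part has Morse index at most $m$.
\end{theorem}

For $p\in\mathbb N$ let $E^s_p$ be the $p$-th min-max critical point for the kernel $K_s^h$, constructed in \cite{cfsyau} and, with a slightly different min-max family, in \cite{florit}. These sets satisfy the assumptions of Theorem \ref{regular}.

\begin{corollary}\label{minmax}
Let $n\ge3$ and $p\in\mathbb N$. As $s\to1^-$, the varifolds $|\partial^*E_p^s|$ subconverge to a minimal hypersurface with integer multiplicities, with index at most $p$ and with the regularity stated in Theorem \ref{regular}. In particular the limit width $\liminf_{s\to1^-}\omega^{-1}(1-s)P_s(E^s_p)$, which is comparable to $p^{1/n}$, is the area, counted with multiplicity, of such a hypersurface.
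\end{corollary}

For $n=3$ this is due to Florit-Simon \cite{florit}, who also obtains $C^{2,\alpha}$ convergence away from finitely many points. We do not prove convergence in that stronger sense. Minimal hypersurfaces of this regularity are of course known to exist (\cite{pitts}, \cite{ss}). What is new is that the nonlocal approximation produces them in every dimension.

The idea behind Theorem \ref{main} is to read $(1-s)P_s$ as the average over $t\in(0,1)$ of the perimeter seen at the resolution $t^{1/(1-s)}$. Where the limit has density $\theta$, a monotonicity formula shows that at most $\lfloor\theta\rfloor$ sheets are visible at each resolution. Since the average number is $\theta$, the density is an integer and all sheets are already separated at each of these resolutions. On a single sheet the Reifenberg theorems of Naber \& Valtorta \cite{nv} then control the true area.

\section{Notation and background material}

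We regard $(M,g)$ as isometrically embedded in some $\R^{n'}$, which gives a meaning to differences of tangent vectors at distinct points. Throughout, $\frac34\le s<1$ and
\[
\sigma:=1-s.
\]
Geodesic balls are denoted by $B_r(x)$, balls in $\R^k$ by $B^k_r(x)$, and the open $r$-neighbourhood of a set $F$ by $F^r$. In $M\times[0,\infty)$ we use the product metric, call the last variable $z$, and write $B_r^+(x)$ for the ball of radius $r$ around $(x,0)$. A set is \emph{$r$-separated} if its points have mutual distances at least $r$.

The boundary $\partial E$ of a measurable set consists of the points all of whose neighbourhoods meet both $E$ and $E^c$ in positive volume. We always choose the representative for which $\ind E$ is locally constant off $\partial E$. If $\Hn(\partial E)<\infty$, then $E$ has finite perimeter and $\partial^*E\subseteq\partial E$. The outer unit normal is denoted by $\nu$. For the theorems of De Giorgi and Federer on sets of finite perimeter see \cite{afp}, and for varifolds see \cite{simon}. We use Allard's rectifiability theorem \cite{allard}: a stationary varifold $V$ whose density is positive $\|V\|$-a.e.\ is rectifiable.

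For a symmetric function $G$ on $M\times M$ and a vector field $X$ with flow $\psi_t$ we put
\[
I_E(G):=\int_E\int_{E^c}G(x,y)\dd y\dd x,\qquad L_XG:=D_XG+\big(\dv X(x)+\dv X(y)\big)G .
\]
If $G$ is locally Lipschitz off the diagonal, $|G|+|D_XG|\le Cd^{-n-s}$ and $I_E(d^{-n-s})<\infty$, then a change of variables and dominated convergence give
\begin{equation}\label{var}
\frac{\mathrm d}{\mathrm dt}I_{\psi_t(E)}(G)=I_{\psi_t(E)}(L_XG).
\end{equation}
Since $|D_Xd|\le\|\nabla X\|_\infty d$, this applies to admissible kernels. So critical points satisfy $I_E(L_XK_s)=0$.

Fix a smooth function $\kappa:[0,\infty)\to[0,1]$ with $\kappa=0$ on $[0,\frac12]$ and $\kappa=1$ on $[1,\infty)$.

\begin{lemma}\label{kernel}
The kernels $K=K_s^h$ are admissible. Uniformly in $s$, they satisfy $|L_X^iK|\le C(X)d^{-n-s}$ for $i\le3$, and
\begin{equation}\label{LL}
|L_XL_YK|(x,y)\le Cd(x,y)^{-n-s}\Big(\big(|X(x)|+|X(y)|\big)\|Y\|_{C^2}+[X](x,y)\,\|Y\|_{C^1}\Big),
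\end{equation}
where $[X](x,y):=|\nabla X(x)|+|\nabla X(y)|+|X(x)-X(y)|/d(x,y)$. These two estimates also hold for the smooth kernels $K^\eps:=\kappa(d/\eps)K$, uniformly for small $\eps$.
\end{lemma}

\begin{proof}
Away from the diagonal all derivatives of $K$ are bounded. Near the diagonal put $k(x,h):=K(x,x+h)$ in a chart. By the kernel estimates of \cite{cfssob},
\[
\big|k(x,h)-g_x(h,h)^{-\frac{n+s}2}\big|\le C|h|^{1-n-s},\qquad|\partial_x^\alpha\partial_h^\beta k(x,h)|\le C_{\alpha\beta}|h|^{-n-s-|\beta|},
\]
uniformly in $s$. The kernel $d^{-n-s}$ obeys the same bounds, because $d^2$ is smooth near the diagonal. This gives \eqref{K1} for $G:=K-d^{-n-s}$. We apply the inequality $|f'|\le C(\ell^{-1}\sup|f|+\ell\sup|f''|)$ on intervals of length $\ell=|h|^{1/2}$ in $x$ and $\ell=|h|^{3/2}$ in $h$, and obtain $|\partial_xG|+|h||\partial_hG|\le C|h|^{1/2-n-s}$. Since
\[
D_X=X(x)\cdot\partial_x+\big(X(x+h)-X(x)\big)\cdot\partial_h,
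\]
\eqref{K2} follows. The same formula gives the bound for $L_X^iK$, as well as
\[
|L_Yk|\le C\|Y\|_{C^1}|h|^{-n-s},\qquad|\partial_xL_Yk|\le C\|Y\|_{C^2}|h|^{-n-s},\qquad|\partial_hL_Yk|\le C\big(\|Y\|_{C^1}+|h|\|Y\|_{C^2}\big)|h|^{-n-s-1}.
\]
These imply \eqref{LL}. The last estimates use only the bounds on $\partial_x^\alpha\partial_h^\beta k$, which $K^\eps$ also satisfies.
\end{proof}

One inequality in \eqref{bbm} is uniform over all sets.

\begin{lemma}\label{upper}
For admissible kernels and every set $F$ of finite perimeter, $\sigma P_s(F)\le(1+C\sigma)\,\omega P(F)$.
\end{lemma}

\begin{proof}
Let $f$ be smooth. The geodesic flow preserves the Liouville measure on the unit tangent bundle $SM$, so
\[
\int_{SM}|f(\exp_x(rv))-f(x)|\le r\int_{SM}|\mathrm df(v)|=2\omega r\int_M|\nabla f|.
\]
In polar coordinates, \eqref{K1} therefore yields
\[
\frac\sigma2\iint|f(x)-f(y)|K_s\le\omega\int_M|\nabla f|\cdot\sigma\int_0^{\operatorname{diam}M}(1+Cr^{1/2})r^{-s}\dd r\le(1+C\sigma)\,\omega\int_M|\nabla f| .
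\]
Now let $f\to\ind F$ in $L^1$ with $\int|\nabla f|\to P(F)$, which is possible by \cite[Prop.~1.4]{mppp}, and use Fatou's lemma.
\end{proof}

We need the Caffarelli--Silvestre extension \cite{cs} on $M$, for which we refer to \cite{cfssob}. If $P_s(E)<\infty$ and $u:=2\cdot\ind E-1$, there is a unique minimizer $U$ of $\int_{M\times(0,\infty)}z^\sigma|\nabla U|^2$ with trace $u$. It is smooth for $z>0$ and $|U|\le1$. Moreover there is a constant $b=b(n,s)$, comparable to $\sigma$, such that for every bounded $F$ with finite energy and trace $f$
\begin{equation}\label{ext}
b\int z^\sigma\langle\nabla U,\nabla F\rangle=\frac\sigma{8\omega}\iint\big(u(x)-u(y)\big)\big(f(x)-f(y)\big)K^h_s(x,y)\dd x\dd y .
\end{equation}
In particular $b\int z^\sigma|\nabla U|^2=\frac\sigma\omega I_E(K_s^h)$.

Three further results are quoted from the literature.

\begin{proposition}[\cite{adm}]\label{adm}
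Let $\Omega\subset\R^n$ be a ball, let $s_j\to1^-$, and let $E_j$ be measurable sets such that
\[
\limsup_{j\to\infty}\frac{1-s_j}{2\omega}\int_\Omega\int_\Omega\frac{|\ind{E_j}(x)-\ind{E_j}(y)|}{|x-y|^{n+s_j}}\dd x\dd y=a<\infty.
\]
Then $(E_j)$ is relatively compact in $L^1_{loc}(\Omega)$, and every limit $E$ satisfies $|D\ind E|(\Omega)\le a$.
\end{proposition}

For a finite measure $\lambda$ on $\R^n$ let
\[
\beta_\lambda(p,t)^2:=t^{-n-1}\inf_H\int_{B^n_t(p)}\operatorname{dist}(q,H)^2\dd\lambda(q),
\]
where $H$ runs over the affine hyperplanes. We call $\lambda$ \emph{$(\eta,\rho)$-flat} if
\[
\int_{B^n_R(x)}\int_0^R\beta_\lambda(p,t)^2\frac{\mathrm dt}t\dd\lambda(p)\le\eta R^{n-1}\quad\text{for all }x\in\R^n,\ R\le2\rho.
\]
After rescaling, the discrete and the rectifiable Reifenberg theorem give the following.

\begin{proposition}[\cite{nv}, Theorems 3.3 and 3.4]\label{nv}
There is a constant $C_n$, and for every $\eps>0$ there is $\eta=\eta(n,\eps)>0$, such that the following holds for Borel sets $S\subseteq B^n_\rho(0)$.
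\begin{enumerate}
\item If $S$ is $2\rho_0$-separated, $\rho_0\le\rho$, and $\lambda=\rho_0^{n-1}\sum_{p\in S}\delta_p$ is $(\eta,\rho)$-flat, then $\lambda(B^n_R(x))\le C_nR^{n-1}$ for all $x$ and all $R\ge\rho_0$.
\item If $0\in S$ and $\Hn\res S$ is finite and $(\eta,\rho)$-flat, then $\Hn(S)\le(1+\eps)\omega\rho^{n-1}$.
\end{enumerate}
\end{proposition}

A \emph{junction} is a cone whose support consists of three or more distinct half-hyperplanes, finite in number, with a common boundary. We write $\sing V$ for the set of points of $\spt\|V\|$ near which this support is not a smooth embedded hypersurface, and $\delta^2V(X)$ for the second derivative of the mass along the flow of $X$. We state Wickramasekera's regularity theorem in terms of tangent cones, as it is applied in \cite{tw}.

\begin{proposition}[\cite{wick}]\label{wick}
Let $V$ be a stationary integral $(n-1)$-varifold in an open set $O\subseteq M$, $n\ge3$. Suppose that $\delta^2V(X)\ge0$ for all $X$ with compact support in $O\setminus\sing V$, and that no tangent cone of $V$ is a junction. Then $\sing V$ is empty if $n\le7$, discrete if $n=8$, and of Hausdorff dimension at most $n-8$ if $n\ge9$.
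\end{proposition}

\section{Proofs}

We fix $\Lambda>0$. From now on $E$ denotes a critical point of $P_s$ with $\sigma P_s(E)\le\Lambda$, and $U$ is its extension. Unless indicated otherwise, the constants $c,C,r_0>0$ depend only on $M$, $A$ and $\Lambda$. Following \cite{davila} and \cite{km} we localize the energy by the measure
\[
\mu(F):=\frac\sigma{2\omega}\int_F\int_M\frac{|\ind E(x)-\ind E(y)|}{d(x,y)^{n+s}}\dd y\dd x
\]
on $M$. On $M\times[0,\infty)$ we use the measure $\tilde\mu:=bz^\sigma|\nabla U|^2\dd x\dd z$. By \eqref{K1} we have $\mu(M)\le C$. Clearly
\begin{equation}\label{off}
\frac{\mathrm d\mu}{\mathrm dx}(x)\le C\sigma\,d(x,\partial E)^{-s}.
\end{equation}
Splitting the inner integral at distance $\sigma r$, we see that for all $x$ and $r$
\begin{equation}\label{err}
\sigma\int_{B_r(x)}\int_M\frac{|\ind E(y)-\ind E(y')|}{d(y,y')^{n+s-1/2}}\dd y'\dd y\le C\,\mathcal E(x,r),\qquad\mathcal E(x,r):=(\sigma r)^{1/2}\big(\mu(B_r(x))+r^{n-s}\big).
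\end{equation}
In particular
\begin{equation}\label{total}
\sigma P_s(E)=\omega\mu(M)+O(\sigma^{1/2}).
\end{equation}

\begin{lemma}\label{identities}
Let $\varphi$ be a smooth function and $Y$ a smooth vector field on $M\times[0,\infty)$, both vanishing outside $B_r^+(x)$.
\begin{enumerate}
\item If $|\nabla^i\varphi|\le r^{-i}$ for $i=0,1,2$, then $\big|\int\varphi\dd\tilde\mu-\int\varphi(\cdot,0)\dd\mu\big|\le C\big(\mathcal E(x,r)+\sigma r^{n-s}\big)$.
\item If $\|Y\|_{C^1}\le1$ and the last component $Y^z$ vanishes at $z=0$, then
\begin{equation}\label{stress}
\Big|\,b\int z^\sigma\Big(|\nabla U|^2\Big(\dv Y+\sigma\frac{Y^z}z\Big)-2\langle\nabla_{\nabla U}Y,\nabla U\rangle\Big)\Big|\le C\,\mathcal E(x,r).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We take $F=\varphi U$ in \eqref{ext}. Using $u^2=1$ on the right and integrating by parts on the left, we get
\[
\int\varphi\dd\tilde\mu-\frac b2\int U^2\dv(z^\sigma\nabla\varphi)=\frac\sigma{2\omega}\iint\varphi(y,0)\,|\ind E(y)-\ind E(y')|\,K^h_s(y,y')\dd y\dd y'.
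\]
Since $|\dv(z^\sigma\nabla\varphi)|\le Cz^\sigma r^{-2}+\sigma z^{\sigma-1}r^{-1}$, the second term is at most $C\sigma r^{n-s}$ in absolute value. By \eqref{K1} and \eqref{err}, replacing $K_s^h$ by $d^{-n-s}$ costs at most $C\mathcal E(x,r)$.

For the second statement let $\Psi_t$ be the flow of $Y$ and $\psi_t$ the flow of $X:=Y(\cdot,0)$. The energy $b\int z^\sigma|\nabla(U\circ\Psi_t^{-1})|^2$ is at least $\frac\sigma\omega I_{\psi_t(E)}(K^h_s)$, with equality at $t=0$. Hence the two derivatives at $t=0$ agree. The first is the integral in \eqref{stress}. As $E$ is critical, the second equals $\frac\sigma\omega I_E(L_X(K^h_s-K_s))$, and \eqref{K1}, \eqref{K2} and \eqref{err} bound it.
\end{proof}

Next we adapt the monotonicity formula of \cite{crs} (see also \cite{msw}, \cite{cfssob}) to admissible kernels. Fix a smooth function $\vartheta$ on $[0,\infty)$ with $\vartheta'<0$ on $[0,1)$, $\vartheta=0$ on $[1,\infty)$ and $\int_{\R^{n-1}}\vartheta(|y|^2)\dd y=1$. Let $\varrho=\varrho_x$ be the distance to $(x,0)$ and put
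\[
\Theta(x,r):=r^{s-n}\int\vartheta(\varrho^2/r^2)\dd\tilde\mu,\qquad W(x,r):=4r^{s-n-2}\,b\int z^\sigma|\vartheta'(\varrho^2/r^2)|\,\langle\varrho\nabla\varrho,\nabla U\rangle^2 .
\]

\begin{lemma}\label{mono}
For all $x\in M$ and $r>0$,
\begin{equation}\label{upperdens}
\mu(B_r(x))+\tilde\mu(B_r^+(x))\le Cr^{n-s}.
\end{equation}
For $0<\rho\le r\le r_0$ the function $\Theta(\cdot,r)$ has Lipschitz constant at most $C/r$, and
\begin{equation}\label{monoeq}
\Theta(x,\rho)+\int_\rho^rW(x,t)\frac{\mathrm dt}t\le\Theta(x,r)+Cr^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $a(r):=1+r^{s-n}\mu(B_r(x))$, with $r$ small. By Lemma \ref{identities},
\[
\Theta(x,r)\le Ca(r),\qquad a(r/2)\le C\big(1+\Theta(x,r)\big)+Cr^{1/2}a(r).
\]
We insert $Y=\vartheta(\varrho^2/r^2)\varrho\nabla\varrho$ in \eqref{stress}. The Hessian of $\varrho^2/2$ differs from the metric by $O(\varrho^2)$, and $(n+1)+\sigma-2=n-s$. So the integral in \eqref{stress} equals $r^{n-s}\big(W-r\partial_r\Theta+O(r^2)\Theta\big)$, and
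\begin{equation}\label{diffmono}
r\partial_r\Theta(x,r)\ge W(x,r)-Cr^{1/2}a(r).
\end{equation}
For $a^*:=\sup_{[\rho,r_0]}a$, which is finite, these three inequalities give $a^*\le C(r_0)+Cr_0^{1/2}a^*$, where the last constant does not depend on $r_0$. If $r_0$ is small, $a^*$ is therefore bounded independently of $\rho$. Together with Lemma \ref{identities} this proves \eqref{upperdens}, and the Lipschitz bound follows. Integration of \eqref{diffmono} gives \eqref{monoeq}.
\end{proof}

We now consider critical points $E_j$ as above with $s_j\to1^-$, and drop the index $j$ from $s$, $\sigma$ and $b$. A \emph{blow-up} is given by scales $\ell_j\to0$ and by embeddings $\Phi_j$ into $M$, defined on balls which exhaust $\R^n$, such that $\ell_j^{-2}\Phi_j^*g$ converges to the Euclidean metric smoothly on compact sets. Rescaled normal coordinates are an example. In a blow-up we pull back all objects by $(x,z)\mapsto(\Phi_j(x),\ell_jz)$, multiply the two measures by $\ell_j^{s-n}$, and denote the results by $E_j$, $U_j$, $\mu_j$, $\tilde\mu_j$. We put $\Theta_j(x,r):=\Theta(\Phi_j(x),\ell_jr)$. Recentring a blow-up at a bounded sequence of points and magnifying it gives another blow-up.

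On compact sets a blow-up satisfies \eqref{upperdens}, and \eqref{monoeq} with error $o(1)$. Moreover, locally uniformly,
\begin{equation}\label{dens}
\frac{\mathrm d\mu_j}{\mathrm dx}(x)=(1+o(1))\frac\sigma{2\omega}\int_{|h|<1}\frac{|\ind{E_j}(x+h)-\ind{E_j}(x)|}{|h|^{n+s}}\dd h+O(\sigma).
\end{equation}
By a \emph{critical sequence} we mean either a blow-up, with limit space $M_\infty:=\R^n$, or the unscaled sequence, with $M_\infty:=M$. In both cases we define varifolds $V_j$ by
\[
V_j(f):=2b\int_0^1\!\!\int z^\sigma|\nabla_xU_j|^2f\big(x,(\nabla_xU_j)^\perp\big)\dd x\dd z .
\]

\begin{lemma}\label{limit}
Every critical sequence has a subsequence with the following properties. The varifolds $V_j$ converge to a stationary varifold $V$ on $M_\infty$, and $\mu_j$ converges weakly-* to $\mu_\infty:=\|V\|$. Both $\tilde\mu_j$ and $2bz^\sigma|\nabla_xU_j|^2\dd x\dd z$ converge weakly-* to $\mu_\infty\otimes\delta_0$. The sets $E_j$ converge in $L^1_{loc}$ to a set $E_\infty$ with $|D\ind{E_\infty}|\le\mu_\infty$.
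\end{lemma}

\begin{proof}
By \eqref{upperdens} we may assume that $\mu_j\to\mu_\infty$ and $V_j\to V$. For fixed test functions and vector fields the errors in Lemma \ref{identities} tend to zero. Thus $\tilde\mu_j\to\mu_\infty\otimes\delta_0$. Let $\zeta(z)$ be a cut-off function equal to $1$ near $0$. The choice $Y=\varphi(x)\zeta(z)z\partial_z$ in \eqref{stress} gives
\[
b\int z^\sigma\varphi\zeta\,\big(|\nabla_xU_j|^2-|\partial_zU_j|^2\big)\to0 .
\]
So the $x$-derivatives carry half of the energy, and $\|V\|=\mu_\infty$. The choice $Y=\zeta(z)X(x)$ now gives $\int(\dv X-\langle\nabla_\nu X,\nu\rangle)\dd V(x,\nu^\perp)=0$, which says that $V$ is stationary. The last assertion follows from Proposition \ref{adm}, applied in almost isometric charts.
\end{proof}

We call such a subsequence \emph{convergent}. In a convergent blow-up, $x_j\to x$ implies
\[
\Theta_j(x_j,r)\to\Theta_\infty(x,r):=r^{1-n}\int\vartheta(|y-x|^2/r^2)\dd\mu_\infty(y).
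\]

\begin{lemma}\label{lower}
Let $\eps>0$. If $\sigma$ and $r$ are sufficiently small, then for all $x\in\partial E$
\[
\Theta(x,r)\ge1-\eps,\qquad\mu(B_r(x))\ge(1-\eps)\omega r^{n-s},\qquad b\int_{B_r^+(x)}z^\sigma|\nabla_xU|^2\ge\frac\omega4r^{n-s}.
\]
\end{lemma}

\begin{proof}
Suppose that $\Theta(x_j,r_j)<1-\eps$ along a sequence with $\sigma\to0$, $r_j\to0$ and $x_j\in\partial E_j$. By Lemma \ref{mono}, $\Theta(y,\rho)\le1-\eps/2$ for all $y\in B_{2c\eps r_j}(x_j)$, all $\rho\le r_j$ and large $j$. The ball $B_{c\eps r_j}(x_j)$ contains density points of both $E_j$ and $E_j^c$. By continuity there are a point $y_j$ in this ball and a radius $\ell_j\le r_j/j$ such that $E_j$ fills exactly half of $B_{\ell_j}(y_j)$. The blow-up at $y_j$ with scale $\ell_j$ has a limit with $\Theta_\infty\le1-\eps/2$ everywhere, and $E_\infty$ fills half of the unit ball. So there is a point $y\in\partial^*E_\infty$. But $|D\ind{E_\infty}|\le\mu_\infty$ and De Giorgi's theorem give $\liminf_{r\to0}\Theta_\infty(y,r)\ge1$, a contradiction.

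Consequently the limit $V$ of any blow-up centred at boundary points has density at least $1$ at the origin. The monotonicity formula for stationary varifolds gives $\mu_\infty(B^n_1(0))\ge\omega$. The other two inequalities now follow by contradiction from Lemma \ref{limit}.
\end{proof}

By Lemma \ref{lower} and \eqref{off}, in a convergent critical sequence $\partial E_j$ converges to $\spt\mu_\infty$ locally in the Hausdorff sense, and $V$ has positive density on its support. By Allard's theorem $V$ is rectifiable. We also obtain a packing estimate: if $S$ is a $\rho$-separated subset of $\partial E_j$ in a fixed compact set, $\rho$ is small and $j$ is large, then
\begin{equation}\label{pack}
\#S\le C\rho^{s-n}\mu_j(S^\rho).
\end{equation}

We say that a sequence $\rho=(\rho_j)$ has \emph{exponent} $t\in(0,1)$ if $\rho_j^{\sigma}\to t$. Then $\rho_j\to0$, and $\rho_j^{n-s}$ is comparable to $\rho_j^{n-1}$. If $R$ has a larger exponent, then $\rho_j/R_j\to0$. Given such a sequence $\rho$ and $\delta>0$, we put
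\begin{equation}\label{Tj}
T_j:=\{x\in\partial E_j:\Theta_j(x,\rho_j)>1+\delta\}.
\end{equation}
The next proposition is the core of the paper. Its first two steps follow the pattern of Allard's proof of integrality \cite{allard}, which is also used in \cite{ht}. We write $x=(x',x_n)$, $H:=\{x_n=0\}$, $Q_a:=(-a,a)^n$ and $Q':=(-1,1)^{n-1}$.

\begin{proposition}\label{planar}
Consider a convergent blow-up with $\mu_\infty=\theta\Hn\res H$ in $Q_4$, where $\theta>0$. Let $\rho$ have an exponent in $(0,1)$ and let $\delta>0$.
\begin{enumerate}
\item The number $\theta$ is an integer. It is odd if and only if $E_\infty$ contains exactly one of the two halves of $Q_2\setminus H$.
\item $\liminf_j|D_n\ind{E_j}|(Q_1)\ge\theta|Q'|$.
\item The set $T_j\cap Q_{1/2}$ can be covered by $o(\rho_j^{1-n})$ balls of radius $\rho_j$.
\item There are sets $F_j\subseteq Q'$ with $|Q'\setminus F_j|\to0$ such that $\{x'\}\times(-1,1)$ meets $\partial E_j$ for every $x'\in F_j$. For any $x_j\in\partial E_j\cap(F_j\times(-1,1))$, every subsequential $L^1_{loc}$ limit of $(E_j-x_j)/\rho_j$ is a half-space bounded by $H$.
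\end{enumerate}
\end{proposition}

\begin{proof}
Put $k:=\lfloor\theta\rfloor$, so that $k\le C$, and write $\chi:=\ind{E_j}$. The set $\partial E_j\cap Q_3$ lies within distance $o(1)$ of $H$. As $V$ is rectifiable, its planes in $Q_4$ are horizontal. Hence the measures $\tau_j:=bz^\sigma|\nabla_{x'}U_j|^2\dd x\dd z$ satisfy $\tau_j(Q_3\times(0,1))\le\eps_j^2$ for some positive $\eps_j\to0$.

In Steps 1--4, $\rho$ is an arbitrary sequence with an exponent. We call $x\in\partial E_j\cap Q_2$ \emph{$\rho$-good} if
\[
\tau_j\big(B^n_r(x)\times(0,r)\big)\le\eps_jr^{n-s}\quad\text{for all }r\in[\rho_j,1],
\]
and \emph{$\rho$-bad} otherwise. A set is \emph{steep} if $|x'-y'|\le|x_n-y_n|$ for any two of its points.

\step1 The $\rho$-bad points can be covered by $o(\rho_j^{1-n})$ balls of radius $\rho_j$.

\smallskip
By Vitali's lemma they are covered by balls $B^n_{5r_i}(x_i)$ with $r_i\ge\rho_j$ and $\sum r_i^{n-s}\le\eps_j$. By \eqref{pack} and \eqref{upperdens}, a $\rho_j$-separated set of bad points has at most $C\eps_j\rho_j^{s-n}=o(\rho_j^{1-n})$ elements.

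\step2 Let $\{x_j^1,\dots,x_j^l\}$ be steep, $\rho_j$-separated sets of $\rho$-good points and let $r_j=o(\rho_j)$. Then
\begin{equation}\label{multi}
\sum_{i=1}^l\Theta_j(x_j^i,r_j)\le\theta+o(1).
\end{equation}

The diameter $d_j$ of the set tends to zero, since the set is steep and close to $H$. We show by induction on $l$ that
\begin{equation}\label{multiind}
\sum_{i=1}^l\Theta_j(x_j^i,r_j)\le\Theta_j(x_j^1,R_j)+o(1)\quad\text{whenever }R_j\le1\text{ and }r_j+d_j=o(R_j).
\end{equation}
The case $R_j=1$ is \eqref{multi}. For $l=1$ this is \eqref{monoeq}. For $l\ge2$ we may pass to subsequences, and we blow up at $x_j^1$ with scale $d_j\ge\rho_j$. Since $x_j^1$ is good, all planes of the new limit varifold are horizontal. Testing its stationarity with horizontal vector fields shows that its weight is invariant under horizontal translations. So the weight is the product of the Lebesgue measure on $\R^{n-1}$ and a measure $\lambda$ on $\R$, and its function $\Theta_\infty$ satisfies
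\begin{equation}\label{product}
\lim_{r\to0}\Theta_\infty(y,r)=\lambda(\{y_n\}),\qquad\lim_{r\to\infty}\Theta_\infty(y,r)=\lambda(\R).
\end{equation}
The rescaled points converge to at least two different limits, and by steepness different limits have different heights. We apply the induction hypothesis, with radius $\eps d_j$, to the points with a given limit $y$. Their contribution to the sum is at most $\Theta_\infty(y,\eps)+o(1)$. Letting $\eps\to0$ we find that the whole sum is at most $\lambda(\R)+o(1)$. On the other hand \eqref{monoeq} gives $\Theta_\infty(0,L)=\lim\Theta_j(x_j^1,Ld_j)\le\liminf\Theta_j(x^1_j,R_j)$ for every $L$. Letting $L\to\infty$ proves \eqref{multiind}.

By Lemma \ref{lower} each summand in \eqref{multi} is at least $1-o(1)$, so $l\le k$. Consequently, for large $j$,
\begin{equation}\label{column}
\begin{gathered}
\text{a $\rho_j$-separated set of $\rho$-good points has at most $k$ elements}\\
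\text{above any subset of $H$ of diameter at most $\rho_j/2$.}
\end{gathered}
\end{equation}

\step3 Let $N_j(r):=\frac1r\big|\{x\in Q'\times(-2,2-r):\chi(x+re_n)\ne\chi(x)\}\big|$. Then for every $t\in(0,1)$
\begin{equation}\label{average}
\theta|Q'|\le Ct+\liminf_{j\to\infty}\int_t^1N_j(a^{1/\sigma})\dd a .
\end{equation}

Put $R_j:=t^{1/\sigma}$. By Step 1 and \eqref{column}, for large $j$ the set $\partial E_j\cap Q_2$ is covered by $CR_j^{1-n}$ balls of radius $R_j$, with $C$ independent of $t$. So $\mu_j(Q_1\cap(\partial E_j)^{R_j})\le CR_j^{\sigma}=Ct$ by \eqref{upperdens}. On the remaining set $\Omega_j:=Q_1\setminus(\partial E_j)^{R_j}$ we use \eqref{dens} and
\[
|\chi(x+h)-\chi(x)|\le|\chi(x+h_ne_n)-\chi(x)|+|\chi(x+h)-\chi(x+h_ne_n)| .
\]
For $x\in\Omega_j$ the first term vanishes if $|h_n|<R_j$. Since $\int_{\R^{n-1}}|h|^{-n-s}\dd h'=(\omega+o(1))|h_n|^{-1-s}$, its contribution to $\mu_j(\Omega_j)$ is at most
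\[
(1+o(1))\,\sigma\int_{R_j}^1N_j(r)r^{-s}\dd r=(1+o(1))\int_t^1N_j(a^{1/\sigma})\dd a .
\]
It remains to show that the second term contributes $o(1)$, since $\mu_j(Q_1)\to\theta|Q'|$. Let $w:=\varphi U_j$, where $\varphi$ is a cut-off function supported in $Q_3\times[0,1)$ and equal to $1$ on $Q_2\times\{0\}$. By Plancherel's theorem in $x$, the contribution is at most $C\sigma\int|\xi'|^s|\hat w(\xi,0)|^2\dd\xi$. We use the one-dimensional trace inequality
\[
\alpha^s|f(0)|^2\le C\int_0^\infty z^\sigma\big(\alpha^2|f|^2+|f'|^2\big)\dd z .
\]
For $\alpha=1$ it follows from the Cauchy--Schwarz inequality, uniformly in $\sigma\le\frac14$, and for other $\alpha>0$ by scaling. With $\alpha=L|\xi'|$ and $L\ge1$ it gives
\[
\sigma\int|\xi'|^s|\hat w(\xi,0)|^2\dd\xi\le C\sigma\int z^\sigma\big(L^{2-s}|\nabla_{x'}w|^2+L^{-s}|\partial_zw|^2\big)\le CL^2(\eps_j^2+\sigma)+CL^{-3/4}.
\]
We let $j\to\infty$ and then $L\to\infty$.

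\step4 Proof of statements 1 and 2.

\smallskip
For $x'\in Q'$ consider the segment $\{x'\}\times(-2,2)$. If it contains a $\rho$-bad point, put $k_j(x'):=0$. Otherwise let $J$ be the open $\rho_j$-neighbourhood, within the segment, of the points of $\partial E_j$ on it. By \eqref{column}, $J$ has at most $k$ components and length at most $4k\rho_j$. Let $k_j(x')\le k$ be the number of components at whose two endpoints $\chi$ takes different values. Off $J$, the function $\chi(x',\cdot)$ agrees with a function with $k_j(x')$ jumps. So the segment contributes at most $rk_j(x')+8k\rho_j$ to $rN_j(r)$.

If a segment meets $l\ge1$ of the balls from Step 1, its boundary points lie in $k+l$ intervals of length $2\rho_j$. For $r\ge\rho_j$ it contributes at most $3(k+1)lr$, and the integral of $l$ over $Q'$ is $o(1)$. Altogether, uniformly for $r\in[\rho_j,1]$,
\begin{equation}\label{count}
N_j(r)\le\int_{Q'}k_j\dd x'+C\frac{\rho_j}r+o(1).
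\end{equation}
Since the exponent of $\rho$ can be arbitrarily small, $N_j(a^{1/\sigma})\le k|Q'|+o(1)$ uniformly for $a\in[t,1]$, for each $t>0$. Now \eqref{average} gives $\theta\le k$, that is $\theta=k$.

Next fix $\rho$ and choose $t_1<1$ larger than its exponent. In \eqref{average} we use the bound just obtained for $a\le t_1$ and \eqref{count} for $a\ge t_1$. Letting $t\to0$, we get
\[
k|Q'|\le t_1k|Q'|+(1-t_1)\liminf_{j\to\infty}\int_{Q'}k_j\dd x' .
\]
Call $x'$ \emph{$\rho$-full} if $k_j(x')=k$. As $k_j\le k$ is integer-valued, the points which are not $\rho$-full form a set of measure $o(1)$. Above a full point, $\chi$ has variation at least $k$ in $(-1,1)$, and its values at the heights $\pm1$ differ exactly if $k$ is odd. This proves statements 1 and 2.

\step5 Proof of statements 3 and 4.

\smallskip
Let $\rho$ be the given sequence and let $R$ have a larger exponent. We claim that
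\begin{equation}\label{one}
\Theta_j(x_j,L\rho_j)\to1\quad\text{for every }L>0
\end{equation}
whenever $x_j$ is $\rho$-good and $x_j'$ is within distance $\rho_j$ of an $R$-full point. Indeed, above that point there are $k$ points which are $R$-good and $2R_j$-separated. At least $k-1$ of them differ in height from $x_j$ by $R_j$ or more. Together with $x_j$ these $k-1$ points form a steep, $R_j$-separated set of $R$-good points. So \eqref{one} follows from \eqref{multi} and Lemma \ref{lower}.

Let $S$ be a maximal $\rho_j$-separated set of $\rho$-good points of $T_j\cap Q_{1/2}$. By \eqref{one}, for large $j$ the discs $B^{n-1}_{\rho_j}(x')$, $x\in S$, contain no $R$-full point. By \eqref{column} they have bounded overlap. Hence $\rho_j^{n-1}\#S\to0$, and with Step 1 we obtain statement 3.

Finally let $F_j$ be the set of points which are both $\rho$-full and $R$-full. A boundary point $x_j$ above $F_j$ is $\rho$-good. As in Step 2, the blow-up at $x_j$ with scale $\rho_j$ has a product limit, and \eqref{product} and \eqref{one} show that $\lambda=\delta_0$. So the limit measure is $\Hn\res H$. Statement 1, applied to this blow-up, shows that the limit set is a half-space bounded by $H$.
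\end{proof}

To pass to general limits we use a diagonal argument. Consider a convergent critical sequence and $x\in M_\infty$, and suppose that the dilations of $\mu_\infty$ about $x$ by factors $1/a$ converge along a sequence $a\to0$. If $M_\infty=M$, dilations are taken in normal coordinates. Let $a_j$ run through this sequence sufficiently slowly. Then $a_j^\sigma\to1$, and the $j$-th objects, dilated by $1/a_j$, form a blow-up converging to the same tangent measure. We call it a \emph{slow blow-up} at $x$. Finitely many other convergent sequences of measures, sets or varifolds can be treated simultaneously. Note that $\rho_j/a_j$ has the same exponent as $\rho_j$.

\begin{proposition}\label{integral}
The limit $V$ of a convergent critical sequence is integral. Up to an $\Hn$-null set, $\partial^*E_\infty$ is the set where its multiplicity is odd. If $\rho$ has an exponent in $(0,1)$, $\delta>0$ and $F\subseteq M_\infty$ is compact, then $T_j\cap F$ can be covered by $o(\rho_j^{1-n})$ balls of radius $\rho_j$.
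\end{proposition}

\begin{proof}
After passing to a subsequence, $\mu_j\res T_j^{\rho_j}$ converges to $f\mu_\infty$ with $0\le f\le1$. At $\mu_\infty$-a.e.\ point $x$ the measure $\mu_\infty$ has a tangent plane with multiplicity $\theta(x)>0$, the function $f$ has a Lebesgue point, and either $x\in\partial^*E_\infty$ or $E_\infty$ has density $0$ or $1$. The last property is Federer's theorem. We apply Proposition \ref{planar} to a slow blow-up at such a point.

By statement 1, $\theta(x)$ is an integer, and it is odd exactly if $x\in\partial^*E_\infty$. Since $|D\ind{E_\infty}|\le\mu_\infty$, this covers $\Hn$-a.e.\ point of $\partial^*E_\infty$. By statement 3 and \eqref{upperdens} we have $f(x)=0$. So $\mu_j\res T_j^{\rho_j}\to0$, and \eqref{pack} gives the covering.
\end{proof}

So far nothing is known about the area of $\partial E_j$. We first estimate it near points where $\Theta$ is close to $1$. For fixed $s$, the method of \cite{nv} was applied to fractional perimeters by Wang, Wei \& Wu \cite{www} and by Wang \& Wang \cite{ww}. The choice of hyperplanes below appears in \cite[Lemma 3.2]{ww}.

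\begin{lemma}\label{reifenberg}
For every $\eps>0$ there is $\delta\in(0,\frac18)$ such that the following holds for sufficiently small $\sigma$ and $r$. If $x\in\partial E$ and $\Theta(x,r)\le1+\delta$, then
\[
\Hn(\partial E\cap B_\rho(y))\le(1+\eps)\omega\rho^{n-1}\quad\text{for all }y\in\partial E\cap B_{\delta r}(x),\ \rho\le\delta r .
\]
\end{lemma}

\begin{proof}
We work in normal coordinates at $y$, which distort lengths in $B_r(y)$ by a factor $1+O(r^2)$. Let $S:=\partial E\cap B_\rho(y)$. By Lemmas \ref{mono} and \ref{lower},
\begin{equation}\label{drop}
\int_0^r\big(W(q,t)+t^2\big)\frac{\mathrm dt}t\le C\delta\quad\text{for all }q\in S.
\end{equation}
Let $\lambda$ be a finite measure on $S$, let $p\in S$ and $t\le r/4$. For fixed $(w,z)\in B_t^+(p)$, the function $q\mapsto(w-q)\cdot\nabla_xU(w,z)+z\partial_zU(w,z)$ is affine. If $\nabla_xU(w,z)\ne0$, its zero set is a competitor in the definition of $\beta_\lambda$. Hence
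\[
t^{n+1}\beta_\lambda(p,t)^2\,|\nabla_xU|^2\le\int_{B^n_t(p)}\big|(w-q)\cdot\nabla_xU+z\partial_zU\big|^2\dd\lambda(q).
\]
Here $(w-q,z)=\varrho_q\nabla\varrho_q+O(t^2)$. We integrate over $B_t^+(p)$ with weight $bz^\sigma$. Using the third inequality of Lemma \ref{lower} on the left and \eqref{upperdens} on the right, we obtain
\[
\beta_\lambda(p,t)^2\le Ct^{1-n}\int_{B_t^n(p)}\big(W(q,4t)+t^2\big)\dd\lambda(q).
\]
With Fubini's theorem and \eqref{drop} this has the following consequence. Suppose that, for some $\rho_0\ge0$, all balls of radius $R\ge\rho_0$ have $\lambda$-measure at most $aR^{n-1}$, and that $\beta_\lambda(p,t)=0$ for $\lambda$-a.e.\ $p$ and all $t<\rho_0$. Then $\lambda$ is $(Ca^2\delta,\rho)$-flat.

Let $S'\subseteq S$ be $2\rho_0$-separated, $0<\rho_0\le\rho$, and let $\lambda=\rho_0^{n-1}\sum_{p\in S'}\delta_p$. We claim that $\lambda$ satisfies the bound with $a=C_n$, and argue by induction on $\#S'$. If it holds with one point removed, then it holds for $S'$ with $a=C_n+1$. For small $\delta$, the first part of Proposition \ref{nv} improves this to $a=C_n$.

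Letting $\rho_0\to0$ we find that $\Hn\res S$ satisfies the bound for all $R>0$, with a dimensional constant. So it is $(C\delta,\rho)$-flat, and the second part of Proposition \ref{nv}, with $\eps/2$ in place of $\eps$, completes the proof.
\end{proof}

\begin{theorem}\label{boundaries}
If $\sigma$ is sufficiently small, then
\begin{equation}\label{ahlfors}
\Hn(\partial E\cap B_r(x))\le Cr^{n-1}\quad\text{for all }x\in M,\ r>0.
\end{equation}
In every convergent critical sequence, $|\partial^*E_j|\to V$ as varifolds.
\end{theorem}

\begin{proof}
We divide the argument into three steps.

\step1 Proof of \eqref{ahlfors}.

\smallskip
Take $\delta$ from Lemma \ref{reifenberg} with $\eps=1$, and let $\rho:=2^{-1/\sigma}$. If $\sigma$ and $r$ are small, the set of $y\in\partial E\cap B_r(x)$ with $\Theta(y,\rho r)>1+\delta$ can be covered by at most $\frac12\rho^{1-n}$ balls of radius $\rho r$. Otherwise a sequence of counterexamples would give a blow-up contradicting Proposition \ref{integral}.

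By \eqref{pack} and \eqref{upperdens}, the other points of $\partial E\cap B_r(x)$ are covered by $C(\delta\rho)^{s-n}$ balls of radius $\delta\rho r$ centred at such points. By Lemma \ref{reifenberg} they have measure at most $C(\delta\rho)^{-\sigma}r^{n-1}\le Cr^{n-1}$.

We repeat this in each of the balls of radius $\rho r$, and so on. The $(n-1)$-th powers of the radii of the $i$-th generation add up to at most $2^{-i}r^{n-1}$. So the points which remain in every generation form an $\Hn$-null set, and the others have measure at most $C\sum_i2^{-i}r^{n-1}$. Large radii are handled by a covering.

\step2 Every subsequential limit $V'$ of $|\partial^*E_j|$ satisfies $\|V'\|\le\mu_\infty$.

\smallskip
Let $\eps\in(0,\frac12)$, take $\delta$ from Lemma \ref{reifenberg}, and let $\rho$ have exponent $t$. Let $F$ be compact, $G_j:=(\partial E_j\cap F)\setminus T_j$ and $R:=\delta\rho_j/2$. In a blow-up we use the rescaled metric in this step. By Proposition \ref{integral} and \eqref{ahlfors}, $\Hn(T_j\cap F)\to0$. For $y\in G_j$ and large $j$, Lemma \ref{lower} and \eqref{off} give
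\[
\mu_j\big(B_R(y)\cap(\partial E_j)^{\eps R}\big)\ge(1-2\eps)\omega R^{n-s}.
\]
If $w\in(\partial E_j)^{\eps R}$, then $B_R(w)$ lies in a ball of radius $(1+\eps)R$ centred on $\partial E_j$. If it meets $G_j$, Lemma \ref{reifenberg} applies to that ball. So $\Hn(G_j\cap B_R(w))\le(1+\eps)^n\omega R^{n-1}$. By Fubini's theorem,
\[
(1-2\eps)R^\sigma\,\Hn(G_j)\le(1+\eps)^n\mu_j(F^R).
\]
Since $R^\sigma\to t$, we can let $j\to\infty$, $t\to1$ and $\eps\to0$ to get $\limsup_j\Hn(\partial E_j\cap F)\le\mu_\infty(F)$. This proves the claim.

\step3 $V'=V$.

\smallskip
By Step 2 we can write $V'=\mu_\infty\otimes V'_x$, where the $V'_x$ are measures of mass at most $1$ on the space of hyperplanes. Let $x$ be a Lebesgue point of $x\mapsto V_x'$ at which $\mu_\infty$ has a tangent plane, say $H$, with multiplicity $\theta$. In a slow blow-up at $x$ the varifolds $|\partial^*E_j|$ converge to $(\theta\Hn\res H)\otimes V'_x$. Statement 2 of Proposition \ref{planar} gives $\int|\nu_n|\dd V_x'(\nu^\perp)\ge1$. Hence $V_x'$ is the unit mass at $H$.
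\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We pass to a convergent subsequence by Lemma \ref{limit}. The limit $V$ is stationary. Proposition \ref{integral} shows that it is integral and that statement 3 holds. Theorem \ref{boundaries} gives the finiteness of the perimeters and the varifold convergence, and the Hausdorff convergence was noted after Lemma \ref{lower}. Statement 2 follows from \eqref{total}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{uniform}]
Along a subsequence of any sequence of counterexamples, both $(1-s_j)P_{s_j}(E_j)$ and $\omega P(E_j)$ would converge to $\omega\|V\|(M)$.
\end{proof}

From now on $n\ge3$ and $K=K_s=K_s^h$, and constants may also depend on $m$. The index bound enters through an estimate for the normal. For smooth stable sets such estimates come from the second variation formula (\cite{ffmmm}, \cite{ddw}, and \cite{florit} on manifolds). We give a direct proof which allows a singular set. Integrals over $\partial E$ are taken with respect to $\Hn$.

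\begin{lemma}\label{normal}
Let $\sigma$ and $r$ be small. Suppose that $E$ has index at most $m$ and that $\partial E$ is smooth outside a closed set $\Sigma$ of Hausdorff dimension at most $n-3$. If $x_0,\dots,x_m\in M$ are $3r$-separated, then for some $i$
\[
\sigma\iint_{(\partial E\cap B_{r/2}(x_i))^2}\frac{|\nu(x)-\nu(y)|^2}{d(x,y)^{n+s}}\le Cr^{n-2-s}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal B(X,Y):=I_E(L_XL_YK)$. By \eqref{var}, $\mathcal B(X,X)$ is the second derivative of $P_s$ along the flow of $X$. With the smooth kernels $K^\eps$ of Lemma \ref{kernel} put $h_\eps(x):=\int(\ind{E^c}-\ind E)(y)K^\eps(x,y)\dd y$, and let $f_X:=\langle X,\nu\rangle$. The identity $I_E(L_YK^\eps)=\int_E\dv(h_\eps Y)$ holds for every set. Differentiating it along the flow of $X$ gives
\[
I_E(L_XL_YK^\eps)=\int_{\partial E}f_X\dv(h_\eps Y)-2\iint_{(\partial E)^2}f_Y(x)f_X(y)K^\eps .
\]
The term $\int_{\partial E}f_Xh_\eps\dv Y=I_E(L_{(\dv Y)X}K^\eps)$ tends to zero with $\eps$, because $E$ is critical. By dominated convergence,
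\begin{equation}\label{second}
\mathcal B(X,Y)=\lim_{\eps\to0}\Big(\int_{\partial E}f_X\langle Y,\nabla h_\eps\rangle-2\iint_{(\partial E)^2}f_Y(x)f_X(y)K^\eps\Big).
\end{equation}

Let $\gamma>0$ be small. Since $n-3<n-2-s$, we can cover $\Sigma$ by finitely many balls centred on $\Sigma$ with radii $\rho_l$ such that $\sum\rho_l^{n-2-s}<\gamma$. Let $\varphi_l$ be cut-off functions which equal $1$ on these balls, vanish outside the doubled balls, and satisfy $|\nabla\varphi_l|\le C/\rho_l$. The function $\zeta:=1-\kappa\big((\sum\varphi_l^2)^{1/2}\big)$ is smooth and vanishes near $\Sigma$, and $|\zeta(x)-\zeta(y)|^2\le C\sum|\varphi_l(x)-\varphi_l(y)|^2$. By \eqref{ahlfors},
\begin{equation}\label{capacity}
\sigma\iint_{(\partial E)^2}|\zeta(x)-\zeta(y)|^2K\le C\sum\rho_l^{n-2-s}\le C\gamma .
\end{equation}

Let $\eta_i\in C_c^\infty(B_r(x_i))$ satisfy $0\le\eta_i\le1$, $\eta_i=1$ on $B_{r/2}(x_i)$ and $r|\nabla\eta_i|+r^2|\nabla^2\eta_i|\le C$. Choose smooth vector fields $Y_i$ supported in $B_r(x_i)$ with $Y_i=\zeta\eta_i\nu$ on $\partial E$. For $i\ne i'$, \eqref{second} and \eqref{ahlfors} give $|\mathcal B(Y_i,Y_{i'})|\le Cr^{n-2-s}$. By the index bound there is therefore an $i$ with
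\[
\mathcal B(Y_i,Y_i)\ge-Cr^{n-2-s}.
\]
Write $\eta:=\eta_i$. For $k=1,\dots,n'$ let $X_k$ be $\eta$ times the tangential part of the $k$-th basis vector of $\R^{n'}$. By \eqref{LL} and \eqref{upperdens},
\[
\sigma|\mathcal B(\zeta^2X_k,X_k)|\le Cr^{n-2-s}+Cr^{-1}\sum\rho_l^{n-1-s}\le Cr^{n-2-s}+C\gamma/r .
\]
Since $\sum_kf_{X_k}X_k=\eta^2\nu$, the terms containing $h_\eps$ cancel when we apply \eqref{second} to the following difference:
\begin{multline*}
\sum_k\mathcal B(\zeta^2X_k,X_k)-\mathcal B(Y_i,Y_i)\\
=\iint_{(\partial E)^2}\eta(x)\eta(y)\Big(\zeta(x)\zeta(y)|\nu(x)-\nu(y)|^2-|\zeta(x)-\zeta(y)|^2\,\nu(x)\cdot\nu(y)\Big)K .
\end{multline*}
We multiply by $\sigma$, use the last three estimates, and let $\gamma\to0$ along a sequence on which $i$ is constant. Then $\zeta\to1$ off $\Sigma$, and Fatou's lemma gives the result.
\end{proof}

We exclude junctions by slicing, as Tonegawa \& Wickramasekera \cite{tw} do for phase interfaces. Lemma \ref{normal} does not bound the curvature of $\partial E_j$. We therefore work with the level sets of a mollification of $\ind{E_j}$ at a well-chosen resolution.

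\begin{proposition}\label{junction}
Under the assumptions of Theorem \ref{regular}, no tangent cone of $V$ is a junction.
\end{proposition}

\begin{proof}
Otherwise a slow blow-up converges to a junction, whose common boundary we take to be $\{0\}\times\R^{n-2}\subset\R^2\times\R^{n-2}$. By the constancy theorem the multiplicity is constant on each half-hyperplane. Two of them, $H_1$ and $H_2$, have linearly independent unit normals $\nu_1,\nu_2\in\R^2\times\{0\}$.

\step1 Choice of a resolution and of a slice.

\smallskip
We apply Lemma \ref{normal} to $m+1$ distant points of the common boundary. After a translation and along a subsequence,
\[
\sigma\iint_{(\partial E_j\cap B^n_1(0))^2}\frac{|\nu(y)-\nu(y')|^2}{|y-y'|^{n+s}}\le C .
\]
Here and below $\nu$ is the Euclidean normal in the chart. This is permitted because it is a uniformly Lipschitz function of the point and the Riemannian normal, and because $\sigma\iint|y-y'|^{2-n-s}\le C$ by \eqref{ahlfors}. Now $\int_{|y-y'|/4}^\infty\rho^{-n-1}\dd(\rho^\sigma)\le C\sigma|y-y'|^{-n-s}$. By Fubini's theorem there is thus $\rho=\rho_j$ with $\frac14\le\rho^\sigma\le\frac12$ and
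\[
\iint_{(\partial E_j\cap B^n_1(0))^2\cap\{|y-y'|<4\rho\}}|\nu(y)-\nu(y')|^2\le C\rho^{n+1}.
\]
We may assume that $(\rho_j)$ has an exponent. For $l=1,2$ define $\alpha_l\ge0$ by
\[
\alpha_l(x)^2:=\rho^{2-2n}\iint_{(\partial E_j\cap B^n_{l\rho}(x))^2}|\nu(y)-\nu(y')|^2 .
\]
Let $\delta\in(0,\frac14)$, $B':=B^{n-2}_{1/4}(0)$ and $\Omega:=B^2_\delta(0)\times B'$. In what follows $j$ is large in terms of $\delta$, and the constants do not depend on $\delta$. We have $\int_\Omega\alpha_2^2\le C\rho^3$. The function $\alpha_2$ vanishes off $(\partial E_j)^{2\rho}$. By \eqref{pack} this set meets $\Omega$ in volume at most $C\rho^s\mu_j(\Omega^{3\rho})\le C\rho\delta$. So $\int_\Omega\alpha_2\le C\rho^2\delta^{1/2}$, and at least half of the points $w\in B'$ satisfy
\begin{equation}\label{slice}
\int_{B^2_\delta(0)}\alpha_2(y,w)\dd y\le C\rho^2\delta^{1/2}.
\end{equation}

Let $\phi$ be a radial mollifier which is positive exactly in $B^n_1(0)$. Put $\phi_\rho:=\rho^{-n}\phi(\cdot/\rho)$, $v:=\ind{E_j}*\phi_\rho$ and $\mathbf n:=\nabla v/|\nabla v|$. For $i=1,2$ we apply statement 4 of Proposition \ref{planar} in finitely many small cubes. They are centred on $H_i$ at distance $\delta/4$ from $\{0\}\times\R^{n-2}$, have one edge parallel to $\nu_i$ and $n-2$ edges parallel to $\{0\}\times\R^{n-2}$, and their projections cover $B'$. The segments in that statement lie in the slices $\R^2\times\{w\}$. So for all $w\in B'$ outside a set of measure $o(1)$ there are points $p_1,p_2\in B^2_{\delta/3}(0)\times\{w\}$ with
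\begin{equation}\label{start}
\operatorname{dist}(p_i,H_i)=o(1),\qquad v(p_i)=\tfrac12+o(1),\qquad\mathbf n(p_i)=\pm\nu_i+o(1).
\end{equation}
We fix $w=w_j$ satisfying \eqref{slice} and \eqref{start}, and put $D:=B^2_{\delta/2}(0)\times\{w\}$.

\step2 The curvature of the level sets.

\smallskip
Since $\alpha_1(x)\le\alpha_2(y)$ for $|x-y|<\rho$, the value of $\alpha_1$ at $x\in\overline D$ is at most the average of $\alpha_2$ over the disc of radius $\rho$ around $x$ in the slice. By \eqref{slice},
\begin{equation}\label{alpha}
\sup_{\overline D}\alpha_1\le C\delta^{1/2},\qquad\int_\Gamma\alpha_1\dd\mathcal H^1\le C\rho\,\delta^{1/2}
\end{equation}
for every curve $\Gamma\subset\overline D$ which is a $1$-Lipschitz graph over a line.

Let $x\in\overline D$ with $\frac14\le v(x)\le\frac34$. We have $\nabla v(x)=-\int_{\partial E_j}\nu(y)\phi_\rho(x-y)$. By the relative isoperimetric inequality, $a:=\int_{\partial E_j}\phi_\rho(x-y)\ge c/\rho$. Hence, for small $\delta$,
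\[
|\nabla v(x)|^2=a^2-\frac12\iint|\nu(y)-\nu(y')|^2\phi_\rho(x-y)\phi_\rho(x-y')\ge\frac{c^2-C\alpha_1(x)^2}{\rho^2}\ge\frac{c^2}{2\rho^2}.
\]
Furthermore $|\nu(y)\wedge\nu(y')|\le|\nu(y)-\nu(y')|$. So the Cauchy--Schwarz inequality and \eqref{ahlfors} give
\[
|\nabla v\wedge\partial_k\nabla v|(x)\le\iint|\nu(y)-\nu(y')|\,\phi_\rho(x-y)\,|\nabla\phi_\rho(x-y')|\le C\rho^{-3}\alpha_1(x).
\]
It follows that
\begin{equation}\label{curv}
|D\mathbf n(x)|\le C\alpha_1(x)/\rho .
\end{equation}

\step3 Two level curves cross.

\smallskip
We follow the level curve $\Gamma_i$ of $v|_D$ through $p_i$ in both directions. As long as $|\mathbf n-\mathbf n(p_i)|\le\frac1{10}$ on it, it is a regular curve and a $1$-Lipschitz graph over the line orthogonal to $\nu_i$. But then \eqref{alpha} and \eqref{curv} give $|\mathbf n-\mathbf n(p_i)|\le C\delta^{1/2}$. For small $\delta$ this bound therefore persists until $\Gamma_i$ reaches the boundary circle of $D$ at both ends.

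Thus $\Gamma_i$ stays within distance $C\delta^{3/2}$ of the diameter of $D$ orthogonal to $\nu_i$, and its endpoints are close to the two ends of that diameter. For small $\delta$ the endpoints of $\Gamma_1$ and $\Gamma_2$ alternate on the circle, so the curves meet. At a common point, $\mathbf n$ is within $C\delta^{1/2}$ of one of $\pm\nu_1$ and of one of $\pm\nu_2$. This is impossible for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
For a vector field $X$ with flow $\psi_t$ put
\[
f_j(t):=\frac{\sigma}\omega P_{s_j}(\psi_t(E_j)),\qquad f(t):=\|(\psi_t)_\#V\|(M).
\]
By Lemma \ref{upper} and the varifold convergence in Theorem \ref{main}, $\limsup_jf_j(t)\le f(t)$. Moreover $f_j(0)\to f(0)$ and $f_j'(0)=f'(0)=0$. By \eqref{var} and Lemma \ref{kernel}, $|f_j'''|\le C(X)$ on $[-1,1]$. Taylor's formula now gives
\[
\limsup_{j\to\infty}f_j''(0)\le\delta^2V(X).
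\]
By \eqref{LL} the quadratic forms $X\mapsto f_j''(0)$ are uniformly bounded on every finite-dimensional space of vector fields. Since the $E_j$ have index at most $m$, the form $\delta^2V$ cannot be negative definite on a space of dimension $m+1$. The multiplicity is constant on each component of the regular part, so this part has Morse index at most $m$.

It also follows that every point $x$ has a ball $B_r(x)$ such that $\delta^2V(X)\ge0$ for all $X$ with compact support in $B_r(x)\setminus\{x\}$. Otherwise we would find $m+1$ vector fields with disjoint supports and negative second variation. If $x\in\sing V$, Propositions \ref{junction} and \ref{wick} apply in this ball. Finitely many such balls cover the compact set $\sing V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{minmax}]
By \cite{cfsyau} and \cite[Theorem 1.1]{florit}, for $s$ close to $1$ the set $E^s_p$ is a critical point with index at most $p$. Its boundary is smooth outside a closed set of Hausdorff dimension at most $n-3$ (indeed at most $n-5$), and
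\[
c(M)\,p^{s/n}\le(1-s)P_s(E_p^s)\le C(M)\,p^{s/n}.
\]
So Theorems \ref{main} and \ref{regular} apply to every sequence $s_j\to1^-$, in particular to one which realizes the limit inferior.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{allard} W.~K. Allard. On the first variation of a varifold. \emph{Ann. of Math.} 95 (1972), 417--491.

\bibitem{adm} L. Ambrosio, G. De Philippis, L. Martinazzi. Gamma-convergence of nonlocal perimeter functionals. \emph{Manuscripta Math.} 134 (2011), 377--403.

\bibitem{afp} L. Ambrosio, N. Fusco, D. Pallara. \emph{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.

\bibitem{bbm} J. Bourgain, H. Brezis, P. Mironescu. Another look at Sobolev spaces. In \emph{Optimal control and partial differential equations}, IOS Press, 2001, 439--455.

\bibitem{crs} L. Caffarelli, J.-M. Roquejoffre, O. Savin. Nonlocal minimal surfaces. \emph{Comm. Pure Appl. Math.} 63 (2010), 1111--1144.

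\bibitem{cs} L. Caffarelli, L. Silvestre. An extension problem related to the fractional Laplacian. \emph{Comm. Partial Differential Equations} 32 (2007), 1245--1260.

\bibitem{cv} L. Caffarelli, E. Valdinoci. Uniform estimates and limiting arguments for nonlocal minimal surfaces. \emph{Calc. Var. Partial Differential Equations} 41 (2011), 203--240.

\bibitem{cfssob} M. Caselli, E. Florit-Simon, J. Serra. Fractional Sobolev spaces on Riemannian manifolds. arXiv:2402.04076.

\bibitem{cfsyau} M. Caselli, E. Florit-Simon, J. Serra. Yau's conjecture for nonlocal minimal surfaces. arXiv:2306.07100.

\bibitem{cdsv} H. Chan, S. Dipierro, J. Serra, E. Valdinoci. Nonlocal approximation of minimal surfaces: optimal estimates from stability. arXiv:2308.06328.

\bibitem{davila} J. D\'avila. On an open question about functions of bounded variation. \emph{Calc. Var. Partial Differential Equations} 15 (2002), 519--527.

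\bibitem{ddw} J. D\'avila, M. del Pino, J. Wei. Nonlocal $s$-minimal surfaces and Lawson cones. \emph{J. Differential Geom.} 109 (2018), 111--175.

\bibitem{dstv} S. Dipierro, J. Serra, R. Tsiamis, E. Valdinoci. Stable $s$-minimal hypersurfaces in dimensions seven and eight. arXiv:2611.17249.

\bibitem{ffmmm} A. Figalli, N. Fusco, F. Maggi, V. Millot, M. Morini. Isoperimetry and stability properties of balls with respect to nonlocal energies. \emph{Comm. Math. Phys.} 336 (2015), 441--507.

\bibitem{florit} E. Florit-Simon. Weyl law and convergence in the classical limit for min-max nonlocal minimal surfaces. arXiv:2406.12162.

\bibitem{guaraco} M.~A.~M. Guaraco. Min-max for phase transitions and the existence of embedded minimal hypersurfaces. \emph{J. Differential Geom.} 108 (2018), 91--133.

\bibitem{ht} J.~E. Hutchinson, Y. Tonegawa. Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory. \emph{Calc. Var. Partial Differential Equations} 10 (2000), 49--84.

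\bibitem{km} A. Kreuml, O. Mordhorst. Fractional Sobolev norms and BV functions on manifolds. \emph{Nonlinear Anal.} 187 (2019), 450--466.

\bibitem{msw} V. Millot, Y. Sire, K. Wang. Asymptotics for the fractional Allen--Cahn equation and stationary nonlocal minimal surfaces. \emph{Arch. Ration. Mech. Anal.} 231 (2019), 1129--1216.

\bibitem{mppp} M. Miranda Jr., D. Pallara, F. Paronetto, M. Preunkert. Heat semigroup and functions of bounded variation on Riemannian manifolds. \emph{J. Reine Angew. Math.} 613 (2007), 99--119.

\bibitem{nv} A. Naber, D. Valtorta. Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps. \emph{Ann. of Math.} 185 (2017), 131--227.

\bibitem{pitts} J.~T. Pitts. \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}. Princeton University Press, 1981.

\bibitem{ss} R. Schoen, L. Simon. Regularity of stable minimal hypersurfaces. \emph{Comm. Pure Appl. Math.} 34 (1981), 741--797.

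\bibitem{simon} L. Simon. \emph{Lectures on geometric measure theory}. Australian National University, 1983.

\bibitem{tw} Y. Tonegawa, N. Wickramasekera. Stable phase interfaces in the van der Waals--Cahn--Hilliard theory. \emph{J. Reine Angew. Math.} 668 (2012), 191--210.

\bibitem{ww} K. Wang, Y. Wang. Improvement of flatness for stationary nonlocal minimal surfaces. arXiv:2612.16649.

\bibitem{www} K. Wang, J. Wei, K. Wu. Quantitative stratification for the fractional Allen--Cahn equation and stationary nonlocal minimal surface. arXiv:2503.16829.

\bibitem{wick} N. Wickramasekera. A general regularity theory for stable codimension 1 integral varifolds. \emph{Ann. of Math.} 179 (2014), 843--1007.

\end{thebibliography}

\end{document}
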